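\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Symmetric Markov processes and existence of calibrated local stochastic volatility models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the McKean--Vlasov equation of a calibrated local stochastic volatility model has a global weak solution when the variance factor is independent of the noise driving the price. The factor may be any positive process with a finite first moment and a finite negative moment of some order. It need not be Markov, bounded or close to a constant. This is a special case of a theorem on inverting the Markovian projection, in which Brownian motion is replaced by a symmetric Feller process whose resolvent is order compact on $L^1$. The proof rests on an identity for the mutual information between the state and the path of the factor. The compactness property of the resolvent turns this identity into almost everywhere convergence of conditional expectations.
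\end{abstract}

\section{Introduction}

Let $\sigma:[0,T]\times(0,\infty)\to(0,\infty)$ be a measurable function, let $W$ be a Brownian motion and let $a=\{a_t\}$ be a strictly positive process independent of $W$. We are concerned with the existence of weak solutions of the equation
\begin{equation}\label{lsv}
dS_t=\sigma(t,S_t)\,S_t\,\sqrt{\frac{a_t}{\Ex(a_t\,|\,S_t)}}\;dW_t,\qquad S_0=x_0>0 .
\end{equation}
Given $S_t$, the squared diffusion coefficient in (\ref{lsv}) has mean $\sigma^2(t,S_t)S_t^2$. By Gy\"ongy's theorem \cite{Gy} one therefore expects $S$ to have the same one-dimensional distributions as Dupire's local volatility model \cite{Du}
\begin{equation}\label{lv}
d\bar S_t=\sigma(t,\bar S_t)\,\bar S_t\,dW_t,\qquad \bar S_0=x_0 .
\end{equation}
Thus $S$ gives the same prices to European options, while its volatility is driven by a prescribed factor. Equation (\ref{lsv}) is known as the calibrated local stochastic volatility model (see \cite{Li,GHL}). Solving it is also called inverting the Markovian projection \cite{LSZ}.

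The equation is routinely solved numerically, but the existence of a solution is a long-standing open problem, even for factors that are independent of $W$ and take finitely many values. The reason is that the function $x\mapsto\Ex(a_t|S_t=x)$ is not continuous under weak convergence of the joint law, and it enters the highest order coefficient.

Several partial results are known. Abergel and Tachet \cite{AT} treated the associated PDE for short times in a perturbative regime. Jourdain and Zhou \cite{JZ} proved global existence for factors with finitely many values. They need an algebraic condition on these values, which holds if the values are close enough to one another. Mustapha \cite{Mu} obtained strong existence and uniqueness for finitely many values in a small range. Lacker, Shkolnikov and Zhang \cite{LSZ} constructed stationary solutions of a time-homogeneous variant with independent noises. Djete \cite{Dj} proved existence under restrictions on the parameters of the factor, and a regularized equation is studied in \cite{BBBS}. For the analogous problem for processes with finitely many jumps see \cite{ALL,LL}. We know of no global existence theorem for (\ref{lsv}) that allows an arbitrary bounded factor, or the Heston or lognormal factors used in practice.

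We prove that, for regular $\sigma$, equation (\ref{lsv}) has a weak solution with the marginals of (\ref{lv}) as soon as
\[
\int_0^T\Ex\,(a_t+a_t^{-\varepsilon})\,dt<\infty\quad\mbox{for some }\varepsilon>0 .
\]
Nothing else is required of the law of $a$. We do not treat uniqueness. Nor do we treat factors correlated with $W$, or factors whose dynamics depends on $S$ (the switching rates in \cite{JZ} may depend on the price).

The argument uses very little about Brownian motion, and we give it in the following setting. Let $A$ be the generator of a Feller process on a space $E$, symmetric with respect to a measure $m$. Let $\mu_t=\rho_t\,m$ be probability measures which solve the Fokker--Planck equation for the operator $c(t,x)A$, that is,
\[
\partial_t\rho=A\pi,\qquad \pi=c\rho .
\]
We look for a process $X$ with marginals $\mu_t$ which, given the factor, is governed by the operator
\begin{equation}\label{gen}
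\frac{a_t}{\Ex(a_t\,|\,X_t=x)}\;c(t,x)\,A .
\end{equation}
Equation (\ref{lsv}) corresponds to $A=\frac12\frac{d^2}{dx^2}$ and $c=\sigma^2x^2$. Generators of L\'evy processes lead to stochastic volatility versions of the local L\'evy models of \cite{CGMY}.

Let $\omega$ denote the whole path of the factor and $\Ex'$ the expectation over $\omega$. The conditional density $p(t,x,\omega)$ of $X_t$ should solve
\begin{equation}\label{pde}
\partial_tp=A(\pi F),\qquad q=\frac p\rho,\quad \beta=\Ex'(aq),\quad F=\frac{aq}{\beta}.
\end{equation}
This is a cross-diffusion system with one component for each $\omega$. In \cite{JZ} it is estimated by a quadratic functional, and this is the origin of the condition on the values of $a$. We use instead the mutual information $\Ex'\int p\log q\,dm$, together with the decomposition
\begin{equation}\label{split}
\log q=\log F-\log a+\log\beta .
\end{equation}
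When (\ref{pde}) is tested with $\log q$, the first term of (\ref{split}) produces a dissipation. The second term does not depend on $x$ and disappears. The third does not depend on $\omega$, so it acts only on the known function $\partial_t\rho$. No smallness is needed.

The dissipation controls $F$ only through the energy of $A$, with the degenerate weight $\pi$. For a general $A$ there is no Sobolev embedding to appeal to, and nothing gives compactness in $\omega$. Here we use the idea of Klimsiak \cite{K}, who solved semilinear systems with measure data by working with almost everywhere convergence. He showed that such convergence follows from two facts. One is a \emph{compactness property} of the resolvent, which is equivalent to its order compactness on $L^1$ and is implied by Meyer's hypothesis (L). The other is that the given sequence is uniformly approximated by its averages over short times. In Section \ref{s2} we adapt this criterion to functions of time and space, localized to the set where the weight is positive.

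In Section \ref{s3} we solve (\ref{pde}) with $A$ replaced by its Yosida approximation, and we prove the entropy estimate. Entropy methods are a standard tool for cross-diffusion systems (see \cite{Ju}). To allow a deterministic initial value we also use the duality estimate of Pierre and Schmitt \cite{PS}. Section \ref{s4} contains the main result, Theorem \ref{main}. In Section \ref{s5} we apply it to (\ref{lsv}), to martingales with Brownian marginals and to jump processes.

\section{Compactness property}\label{s2}

\subsection{Symmetric Feller processes}

Throughout, $E$ is a locally compact separable metric space and $m$ is a Radon measure on $E$ with full support. We fix a conservative Feller process on $E$ which is symmetric with respect to $m$. Its resolvent is $\{R_\alpha\}$, and its generator on $C_0(E)$ is $(A,D(A))$. We put
\[
K_\alpha=\alpha R_\alpha,\qquad A_\alpha=\alpha(K_\alpha-I),\qquad\alpha>0 .
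\]
Each $K_\alpha$ is an $m$-symmetric Markov kernel, and hence a contraction on $L^p(m)$. As $\alpha\to\infty$, we have $K_\alpha h\to h$ in $L^1(m)$ for $h\in L^1(m)$, and $A_\alpha\psi=K_\alpha A\psi\to A\psi$ uniformly for $\psi\in D(A)$. We write $\|\cdot\|_p$ for the norm of $L^p(m)$ and $\langle h,h'\rangle=\int hh'\,dm$. For $h\in L^2(m)$ let
\[
\EE_\alpha(h)=-\langle A_\alpha h,h\rangle=\frac\alpha2\iint(h(x)-h(y))^2\,K_\alpha(x,dy)\,m(dx).
\]
The operator $-A_\alpha$ is the function $\lambda\mapsto\alpha\lambda/(\alpha+\lambda)$ of a nonnegative self-adjoint operator. Therefore
\begin{equation}\label{mono}
\EE_\alpha(h)\le\EE_{\alpha'}(h),\qquad \alpha\le\alpha' .
\end{equation}

\begin{definition}
The resolvent has the \emph{compactness property} if for every $\alpha>0$ and every nonnegative $v\in L^1(m)$ the set $\{K_\alpha u:0\le u\le v\}$ is relatively compact in $L^1(m)$.
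\end{definition}

By \cite[Section 4]{K}, this is equivalent to the property of the same name introduced there. The following sufficient condition goes back to Mokobodzki (see \cite[Section 2]{K}).

\begin{lemma}\label{L}
If $R_\alpha(x,\cdot)\ll m$ for all $x\in E$ and $\alpha>0$, then the resolvent has the compactness property.
\end{lemma}
\begin{proof}
Let $0\le u_k\le v$. Since $\|u_k-u_k\wedge N\|_1\le\|(v-N)^+\|_1$, we may assume that $v$ is bounded. A subsequence of $\{u_k\}$ converges weakly$^*$ in $L^\infty(m)$. Along it, $K_\alpha u_k$ converges at every point and is dominated by $K_\alpha v\in L^1(m)$.
\end{proof}

\subsection{A criterion for strong convergence}

Fix $T>0$, and let $Q_s=(s,T)\times E$ and $Q=Q_0$. Integrals over these sets are taken with respect to $dt\otimes m$, and $K_\alpha$ acts in the space variable. Condition (\ref{M}) below is a resolvent form of the small time conditions in \cite[Section 2.1]{K}. The product argument in the proof is familiar from variants of the Aubin--Lions lemma (see \cite{Mo}).

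\begin{theorem}\label{crit}
Assume the compactness property. Let $\rho^k,\rho\ge0$ be measurable functions on $Q$ such that $\sup_{k,t}\|\rho^k_t\|_1<\infty$ and $\rho^k_t\to\rho_t$ in $L^1(m)$ for every $t\in(0,T)$. Let $\varphi^k,z^k:Q\to[0,1]$ be measurable, with $\varphi^k\to\varphi$ a.e. Put $u^k=\rho^kz^k$ and $w^k=\varphi^kz^k$. Suppose that $\{u^k_t\}$ converges weakly in $L^1(m)$ for every $t\in(0,T)$, and that
\begin{equation}\label{M}
\lim_{\alpha\to\infty}\limsup_{k\to\infty}\int_{Q_s}\rho\,|w^k-K_\alpha w^k|=0,\qquad s\in(0,T).
\end{equation}
Then $\{u^k\}$ converges weakly in $L^1(Q)$ and strongly in $L^1(\{\varphi>0\})$.
\end{theorem}
\begin{proof}
By dominated convergence in $t$, $\rho^k\to\rho$ in $L^1(Q)$ and $\{u^k\}$ converges weakly in $L^1(Q)$. Its limit has the form $u=\rho z$ with $0\le z\le1$, and $u^k_t\to u_t$ weakly for a.e. $t$. We have $\|u^k_t-u^k_t\wedge\rho_t\|_1\to0$, so the compactness property gives $K_\alpha u^k_t\to K_\alpha u_t$ in $L^1(m)$ for such $t$. Hence $K_\alpha u^k\to K_\alpha u$ in $L^1(Q)$.

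It suffices to prove the strong convergence along a subsequence for which $w^k\to w$ weakly$^*$ in $L^\infty(Q)$. Then $\rho w=\rho\varphi z$. By symmetry of $K_\alpha$,
\[
\int_{Q_s}u^kw^k=\int_{Q_s}(K_\alpha u^k)\,w^k+\int_{Q_s}u^k(w^k-K_\alpha w^k).
\]
Let $k\to\infty$, then $\alpha\to\infty$, and finally $s\to0$. Since $u^k\le\rho^k$, condition (\ref{M}) yields
\[
\int_Qu^kw^k\to\int_Quw=\int_Q\rho\varphi z^2 .
\]
Now $u^kw^k-\rho\varphi(z^k)^2\to0$ in $L^1(Q)$, and $\int_Q\rho\varphi zz^k\to\int_Q\rho\varphi z^2$. Therefore $\int_Q\rho\varphi(z^k-z)^2\to0$, which gives the assertion.
\end{proof}

The entropy estimate will control $\sqrt F$ rather than $q$. The next inequality passes from one to the other without any bounds on $a$.

\begin{lemma}\label{bias}
Let $a>0$ be a random variable on a probability space $(\Omega',\FF',P')$ and let $\delta>0$. For $i=1,2$ let $q_i$ be a probability density with respect to $P'$ such that $\beta_i=\Ex'(aq_i)<\infty$, and let $\varphi_i\in[0,1]$. Put
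\[
G_i=(aq_i/\beta_i)^{1/2},\qquad\eta_i=\Ex'(q_i\one_{\{a<\delta\}}),\qquad
\Delta=\|\varphi_1G_1-\varphi_2G_2\|_{L^2(P')} .
\]
Then for every $B\in\FF'$,
\[
|\varphi_1\Ex'(\one_Bq_1)-\varphi_2\Ex'(\one_Bq_2)|\le(1+8\beta_1/\delta)\,\Delta+2\eta_1+2\eta_2 .
\]
\end{lemma}
\begin{proof}
Suppose that $r=\beta_1/\beta_2\le1$. Then $q_1-rq_2=\beta_1(G_1^2-G_2^2)/a$ and $1-r=\Ex'(q_1-rq_2)$. Splitting $\Omega'$ into $\{a\ge\delta\}$ and $\{a<\delta\}$, we get
\[
\Ex'|q_1-q_2|\le2\Ex'|q_1-rq_2|\le2\delta^{-1}(\beta_1\wedge\beta_2)\,\Ex'|G_1^2-G_2^2|+2\eta_1+2\eta_2 .
\]
The inequality between the outer terms is symmetric in the indices, so it also holds for $r>1$. The $G_i$ are unit vectors of $L^2(P')$. Consequently,
\[
\Ex'|G_1^2-G_2^2|\le2\|G_1-G_2\|_{L^2(P')},\quad|\varphi_1-\varphi_2|\le\Delta,\quad
\varphi_1\|G_1-G_2\|_{L^2(P')}\le2\Delta .
\]
It remains to note that the quantity to be estimated is at most $|\varphi_1-\varphi_2|+\varphi_1\Ex'|q_1-q_2|$.
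\end{proof}

\section{Systems with bounded generators}\label{s3}

Let $\{\mu_t,\,t\in[0,T]\}$ be probability measures on $E$ and let $c\ge0$ be a Borel function on $Q$. Let $(\Omega',\FF',\{\FF'_t\},P')$ be a filtered probability space satisfying the usual conditions. We make the following assumptions.
\begin{enumerate}
\item[(H1)] $\mu_t=\rho_t\,m$ for $t>0$, the function $\pi=c\rho$ belongs to $L^1(Q)$, and
\[
\int\psi\,d\mu_t=\int\psi\,d\mu_0+\int_0^t\langle A\psi,\pi_s\rangle\,ds,\qquad\psi\in D(A),\ t\in[0,T].
\]
\item[(H2)] For every $s>0$ the curve $t\mapsto\rho_t\in L^1(m)$ is the integral on $[s,T]$ of a function $\dot\rho\in L^1(Q_s)$, and
\[
J(s):=\int_{Q_s}|\dot\rho|\log\Big(2+\frac{|\dot\rho|}{\rho}\Big)<\infty .
\]
The integrand is understood to be $0$ where $\dot\rho=0$.
\item[(H3)] At least one of the following holds:
\begin{enumerate}
\item[(a)] $J(0)<\infty$,
\item[(b)] $\|R_1h\|_\infty\le C_0\|h\|_1$ for all $h\in L^1(m)$, and $\int_{Q_s}\rho\log^+(1/\pi)<\infty$ for every $s>0$.
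\end{enumerate}
\item[(H4)] $a$ is a progressively measurable process on $\Omega'$, $a>0$ a.e. with respect to $dt\otimes P'$, and for some $\varepsilon\in(0,1]$,
\[
\int_0^T\Ex'(a_t+a_t^{-\varepsilon})\,dt<\infty .
\]
\end{enumerate}
Alternative (b) of (H3) is meant for the case where $\mu_0$ is a Dirac measure.

\subsection{The regularized system}

Fix an integer $n\ge1$. Taking $\psi=K_nh$ with $h\in C_0(E)$ in (H1), we see that the measure $\mu_tK_n$ has a density $\nu^n_t$ for every $t\in[0,T]$, and that
\begin{equation}\label{yos}
\nu^n_t=\nu^n_0+\int_0^tA_n\pi_s\,ds .
\end{equation}
For $t>0$ we have $\nu^n_t=K_n\rho_t$. Hence $A_n\pi=K_n\dot\rho$ a.e.

We modify the pair $(\nu^n,\pi)$ slightly, so that the ratio of the second function to the first is bounded. Fix a bounded, strictly positive probability density $g$. Choose $l_n\ge n$ so large that $\pi^n=\pi\wedge(l_ng)$ satisfies $\|\pi-\pi^n\|_{L^1(Q)}\le n^{-2}$, and put
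\[
g_n=\frac{g+K_ng}{n}+nK_n\int_0^T(\pi_s-\pi^n_s)\,ds,\qquad
\rho^n_t=\nu^n_0+g_n+\int_0^tA_n\pi^n_s\,ds .
\]
Then $\|g_n\|_1\le3/n$, and $\rho^n_t$ has mass $Z_n=1+\|g_n\|_1\le4$. By (\ref{yos}), $\rho^n_t\ge\nu^n_t+(g+K_ng)/n$. It follows that
\begin{equation}\label{data1}
\rho^n_t\to\rho_t\ \mbox{ in }L^1(m)\mbox{ for }t>0,\qquad\pi^n\le nl_n\rho^n,\qquad\rho^n_t\le(1+n^2l_nT)\rho^n_0 .
\end{equation}
Moreover,
\begin{equation}\label{data2}
\dot\rho^n=A_n\pi^n,\qquad\|\dot\rho^n-K_n\dot\rho\|_{L^1(Q)}\le2/n .
\end{equation}

Let $\Lambda\ge2$. By a \emph{simple factor with bound} $\Lambda$ we mean an adapted step process $\bar a$ with values in $[\Lambda^{-1},\Lambda]$ which, as a function of $\omega$, is measurable with respect to a finite partition $\PP$ of $\Omega'$ into sets of probability at least $\Lambda^{-1}$. We fix such a factor for the rest of this section.

\begin{lemma}\label{ode}
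There is a positive function $p(t,x,\omega)$, $\PP$-measurable in $\omega$, such that $\Ex'p=\rho^n$ and
\begin{equation}\label{sys}
p_t=\rho^n_0+\int_0^tA_nf_s\,ds,\qquad f=\pi^nF,
\end{equation}
where $q=p/\rho^n$, $\beta=\Ex'(\bar aq)$ and $F=\bar aq/\beta$. The functions $q$ and $F$ are bounded away from zero and do not exceed $\Lambda$. Moreover, $\int p_t\,dm=Z_n$ for all $t$ and $\omega$.
\end{lemma}
\begin{proof}
In the space of $\PP$-measurable elements of $L^1(m\otimes P')$ consider the equation
\[
p_t=\rho^n_0+\int_0^tA_n\Phi_s(p_s)\,ds,\qquad
\Phi_t(p)=\frac{\pi^n_t\,\bar a_t\,p^+}{\Ex'(\bar a_tp^+)\vee(\rho^n_t/\Lambda)} .
\]
For $\delta>0$ the map $y\mapsto y/(\Ex'y\vee\delta)$ is Lipschitz with constant $2/\delta$ on the positive cone of $L^1(P')$. Hence, by (\ref{data1}), $\Phi_t$ is Lipschitz uniformly in $t$, and the equation has a unique solution. We take a version of it that is absolutely continuous in $t$ for a.e. $x$.

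With $\kappa=\Lambda^2n^2l_n$ we have $\partial_tp\ge-n\Phi(p)\ge-\kappa p^+$. Thus $p_t\ge e^{-\kappa T}\rho^n_0$, and by (\ref{data1}) $q$ is bounded away from zero.

Let $u=\Ex'p-\rho^n$. Since $\Lambda\bar a\ge1$,
\[
0\le\pi^n-\Ex'\Phi(p)=\pi^n\Big(1-\frac{\Lambda\Ex'(\bar ap)}{\rho^n}\Big)^+\le nl_n|u| .
\]
Also $u_t=\int_0^tA_n(\Ex'\Phi_s(p_s)-\pi^n_s)\,ds$, so $u=0$ by Gronwall's lemma. Therefore $\Ex'(\bar ap)\ge\rho^n/\Lambda$ and $\Phi(p)=\pi^nF$. The upper bounds follow from $\Ex'q=\Ex'F=1$, and the last assertion follows from $\int A_nf\,dm=0$.
\end{proof}

\subsection{Entropy estimates}

Below, $C$ denotes constants which may depend on $\varepsilon$, $g$, the data in (H1)--(H3) and an upper bound for $\int_0^T\Ex'(\bar a_t+\bar a_t^{-\varepsilon})\,dt$. They do not depend on $n$ or $\Lambda$. By Jensen's inequality, $\beta^{-\varepsilon}\le\Ex'(\bar a^{-\varepsilon}q)$. Since $\int p_t\,dm=Z_n$, it follows that
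\begin{equation}\label{mom}
\int_Q\rho^n(\beta+\beta^{-\varepsilon})\le Z_n\int_0^T\Ex'(\bar a_t+\bar a_t^{-\varepsilon})\,dt\le C .
\end{equation}
Put $G=\sqrt F$ and
\begin{align*}
H(t)&=\Ex'\int p_t\log q_t\,dm,\\
D(t)&=n\iint\pi^n_t(x)\,\|G_t(x)-G_t(y)\|^2_{L^2(P')}\,K_n(x,dy)\,m(dx).
\end{align*}
Then $H(0)=0$, and $H\ge0$ because $\Ex'q=1$.

\begin{proposition}\label{ent}
For every $s\in[0,T)$,
\[
\int_s^TD(t)\,dt\le H(s)+\varepsilon^{-1}J(s)+C+2n^{-1}\log\Lambda .
\]
\end{proposition}
\begin{proof}
Since $\log q$ is bounded, $H$ is absolutely continuous and
\[
H'=\Ex'\int(\dot p\log q+\dot p-q\dot\rho^n)\,dm=\Ex'\langle A_nf,\log q\rangle .
\]
Insert $\log q=\log F-\log\bar a+\log\beta$. The second term contributes nothing, as $\int A_nf\,dm=0$. The third contributes $\langle\dot\rho^n,\log\beta\rangle$, as $\Ex'f=\pi^n$. The first contributes
\[
\Ex'\langle f,A_n\log F\rangle=-n\iint\pi^n(x)\,\Ex'\Big(F(x)\log\frac{F(x)}{F(y)}\Big)K_n(x,dy)\,m(dx).
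\]
Both $F(x)$ and $F(y)$ are probability densities with respect to $P'$, and relative entropy dominates the squared $L^2$ distance between the square roots. Thus
\begin{equation}\label{dH}
H'+D\le\langle\dot\rho^n,\log\beta\rangle .
\end{equation}
By (\ref{data2}) and the bound $|\log\beta|\le\log\Lambda$,
\[
\int_{Q_s}|\dot\rho^n\log\beta|\le\int_{Q_s}|\dot\rho|\,K_n|\log\beta|+2n^{-1}\log\Lambda .
\]
We use Young's inequality $xy\le x\log(2+x/r)+re^y$, valid for $x,y\ge0$ and $r>0$, with $x=|\dot\rho|$, $y=\varepsilon K_n|\log\beta|$ and $r=\rho$. Together with Jensen's inequality it gives
\[
\varepsilon\int_{Q_s}|\dot\rho|\,K_n|\log\beta|\le J(s)+\int_Q\rho\,K_n(\beta^\varepsilon+\beta^{-\varepsilon})\le J(s)+C .
\]
In the last step we used the symmetry of $K_n$, the inequality $K_n\rho\le\rho^n$ and (\ref{mom}). Integrating (\ref{dH}) over $(s,T)$ completes the proof.
\end{proof}

Under (H3)(a) we shall take $s=0$. Under (H3)(b) we need a bound for $H$ at positive times. Let $\ell^n=\log\Lambda\wedge\log^+(1/\pi^n)$.

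\begin{lemma}\label{dual}
If {\rm(H3)(b)} holds, then $\int_s^TH(t)\,dt\le C+\int_{Q_s}\rho^n\ell^n$ for every $s\in(0,T)$.
\end{lemma}
\begin{proof}
By the resolvent equation, $\|R_\alpha h\|_\infty\le2C_0\|h\|_1$ for $\alpha\ge1/2$. Hence $\|\nu^n_0\|_\infty\le2nC_0$ and $\|\rho^n_0\|_\infty\le C(n+1)$. The functions $f$ and $p$ are bounded, so (\ref{sys}) also holds in $L^2(m)$. With $\theta=n/(n+1)$, the resolvent equation also gives
\[
U:=(I-A_n)^{-1}=\frac{1}{n+1}\,I+\theta^2R_\theta .
\]
For fixed $\omega$,
\[
\frac{d}{dt}\langle p,Up\rangle=2\langle f,Up-p\rangle\le-\langle f,p\rangle+4C_0Z_n\|f\|_1 .
\]
Since $\langle p_T,Up_T\rangle\ge0$, $\langle p_0,Up_0\rangle\le C$ and $\Ex'f\le\pi$, we obtain
\begin{equation}\label{fp}
\Ex'\int_Qfp\le C .
\end{equation}
Where $\pi^n>0$ we have $q=f\beta/(\bar a\pi^n)$, and $q\le\Lambda$ everywhere. Therefore
\[
\log q\le f+\beta+\varepsilon^{-1}\bar a^{-\varepsilon}+\ell^n .
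\]
Multiply this by $p$, integrate, and apply (\ref{mom}) and (\ref{fp}).
\end{proof}

\section{Existence of calibrated processes}\label{s4}

Let $X$ be the coordinate process on the space $\mathbb D$ of c\`adl\`ag paths from $[0,T]$ to $E$. On $\Omega'\times\mathbb D$ put $\GG_t=\FF'\vee\sigma(X_s,s\le t)$. Thus the whole path of the factor is $\GG_0$-measurable.

\begin{definition}
A probability measure $P$ on $\Omega'\times\mathbb D$ with first marginal $P'$ is a \emph{calibrated solution} for (\ref{gen}) if
\begin{enumerate}
\item[(a)] $X_t$ has law $\mu_t$ for every $t\in[0,T]$,
\item[(b)] there is a Borel function $\beta$ such that $\beta(t,X_t)=\Ex(a_t|X_t)$ for a.e. $t$, and for every $\psi\in D(A)$ the process
\[
\psi(X_t)-\int_0^t\frac{a_s}{\beta(s,X_s)}\,c(s,X_s)\,A\psi(X_s)\,ds
\]
is a $\{\GG_t\}$-martingale,
\item[(c)] $X_0$ is independent of $\FF'$, and for every $t$ the $\sigma$-fields $\sigma(X_s,s\le t)$ and $\FF'$ are conditionally independent given $\FF'_t$.
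\end{enumerate}
\end{definition}

Condition (c) says that $X$ does not anticipate the factor.

In this section we assume (H1)--(H4) and the compactness property. Truncating $a$ and approximating the truncations by adapted step processes with finitely many values, we find simple factors $a^k$, with bounds $\Lambda_k$ and partitions $\PP_k$, such that
\begin{equation}\label{ak}
\int_0^T\Ex'|a^k_t-a_t|\,dt\to0,\qquad\sup_k\int_0^T\Ex'(a^k_t)^{-\varepsilon}\,dt<\infty .
\end{equation}
Take $\Lambda=\Lambda_k$ in the definition of $\ell^n$. As $n\to\infty$, $\rho^n\ell^n$ converges in $L^1(Q)$ to $\rho\,(\log\Lambda_k\wedge\log^+(1/\pi))$. We choose $n_k\ge k\vee\log\Lambda_k$ so large that for $n=n_k$ the distance to this limit is at most $1$.

From now on an index $k$ marks the objects of Section \ref{s3} built from $n=n_k$ and $\bar a=a^k$. So we write $\rho^k,\pi^k,Z_k,p^k,q^k,\beta^k,G^k,H^k,D^k$. We claim that
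\begin{equation}\label{D}
\sup_k\int_s^TD^k(t)\,dt<\infty,\qquad s\in(0,T).
\end{equation}
Under (H3)(a) this is Proposition \ref{ent} with initial time $0$. Under (H3)(b), Lemma \ref{dual} provides times $s_k\in(s/2,s)$ with $\sup_kH^k(s_k)<\infty$, and we apply Proposition \ref{ent} with initial time $s_k$.

\begin{proposition}\label{conv}
Along a subsequence, the functions $v^k=\Ex'(a^kp^k)=\rho^k\beta^k$ converge weakly in $L^1(Q)$ and strongly in $L^1(\{\pi>0\})$. Their limit $v$ is strictly positive a.e. on $\{\pi>0\}$.
\end{proposition}
\begin{proof}
Let $B$ be an element of one of the partitions $\PP_j$. We shall apply Theorem \ref{crit} to
\[
z^k=\Ex'(\one_Bq^k),\qquad\varphi^k=\pi^k\wedge1,\qquad\varphi=\pi\wedge1 .
\]

Step 1. Let $u^k=\rho^kz^k=\Ex'(\one_Bp^k)$. By (\ref{sys}), for $\psi\in D(A)$,
\[
|\langle u^k_t-u^k_s,\psi\rangle|\le\|A\psi\|_\infty\int_s^t\|\pi_r\|_1\,dr,\qquad s\le t .
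\]
For fixed $t>0$ the sequence $\{u^k_t\}$ is relatively weakly compact in $L^1(m)$, because $0\le u^k_t\le\rho^k_t\to\rho_t$. The space $C_0(E)$ is separable and $D(A)$ is dense in it. By the Arzel\`a--Ascoli theorem and a diagonal argument we may therefore assume that $\{u^k_t\}$ converges weakly for every $t>0$ and each of the countably many sets $B$.

Step 2. We now bound the energy of $\varphi^kG^k$. For brevity write $n=n_k$. Truncation at level $1$ is increasing and $1$-Lipschitz, so
\begin{align*}
\EE_n(\varphi^k_t)&\le\frac n2\iint(\pi^k_t(x)-\pi^k_t(y))(\varphi^k_t(x)-\varphi^k_t(y))\,K_n(x,dy)\,m(dx)\\
&=-\langle A_n\pi^k_t,\varphi^k_t\rangle\le\|\dot\rho^k_t\|_1 .
\end{align*}
Let
\[
\Delta^k(t,x,y)=\|\varphi^k_t(x)G^k_t(x)-\varphi^k_t(y)G^k_t(y)\|_{L^2(P')}\le2 .
\]
Since $(\varphi^k)^2\le\pi^k$ and $G^k_t(y)$ is a unit vector,
\[
\Delta^k(t,x,y)^2\le2\pi^k_t(x)\|G^k_t(x)-G^k_t(y)\|^2_{L^2(P')}+2(\varphi^k_t(x)-\varphi^k_t(y))^2 .
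\]
Hence $\Ex'\EE_n(\varphi^k_tG^k_t)\le D^k(t)+2\|\dot\rho^k_t\|_1$. By (\ref{mono}), (\ref{data2}) and (\ref{D}), for every $s>0$ there is a constant $C_s$ such that
\[
\int_s^T\!\!\iint(\Delta^k)^2\,K_\alpha(x,dy)\,m(dx)\,dt\le C_s/\alpha,\qquad\alpha\le n_k .
\]
Let $\lambda_\alpha$ be the measure $\rho_t(x)K_\alpha(x,dy)\,m(dx)\,dt$ on $(s,T)\times E\times E$. Write $\rho=\rho\wedge N+(\rho-N)^+$ and apply Schwarz's inequality to the first part. This gives
\[
\int\Delta^k\,d\lambda_\alpha\le(NTC_s/\alpha)^{1/2}+2\|(\rho-N)^+\|_{L^1(Q)},\qquad\alpha\le n_k .
\]
As $N$ is arbitrary,
\begin{equation}\label{Delta}
\lim_{\alpha\to\infty}\limsup_{k\to\infty}\int\Delta^k\,d\lambda_\alpha=0 .
\end{equation}

Step 3. Let $w^k=\varphi^kz^k$, let $\delta,N>0$, and put $\eta^k=\Ex'(q^k\one_{\{a^k<\delta\}})\le1$. By Lemma \ref{bias} and the fact that $0\le w^k\le1$,
\[
|w^k_t(x)-w^k_t(y)|\le(1+8N/\delta)\Delta^k(t,x,y)+\one_{\{\beta^k_t(x)>N\}}+2\eta^k_t(x)+2\eta^k_t(y).
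\]
By (\ref{mom}) and (\ref{ak}),
\[
\int_Q\rho^k\one_{\{\beta^k>N\}}\le C/N,\qquad
\int_Q\rho^k\eta^k=Z_k\int_0^TP'(a^k_t<\delta)\,dt\le C\delta^\varepsilon .
\]
The $(t,x)$-marginal of $\lambda_\alpha$ has density $\rho$, and its $(t,y)$-marginal has density $K_\alpha\rho$. Both $\rho^k$ and $K_\alpha\rho$ tend to $\rho$ in $L^1(Q)$. Using (\ref{Delta}) we therefore get
\[
\limsup_{\alpha\to\infty}\limsup_{k\to\infty}\int_{Q_s}\rho\,|w^k-K_\alpha w^k|\le C/N+C\delta^\varepsilon .
\]
Letting $N\to\infty$ and $\delta\to0$ proves (\ref{M}). By Theorem \ref{crit}, $\Ex'(\one_Bp^k)$ converges weakly in $L^1(Q)$ and strongly in $L^1(\{\pi>0\})$.

Step 4. For fixed $j$, the function $\Ex'(a^jp^k)$ is a finite combination of the functions $\Ex'(\one_Bp^k)$, $B\in\PP_j$, with bounded coefficients depending only on $t$. So it converges in the same two senses as $k\to\infty$. Furthermore,
\[
\|v^k-\Ex'(a^jp^k)\|_{L^1(Q)}\le Z_k\int_0^T\Ex'|a^k_t-a^j_t|\,dt ,
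\]
which is small for large $j$ and $k$. This proves the convergence of $\{v^k\}$. Finally, along a further subsequence $\beta^k\to v/\rho$ a.e. on $\{\pi>0\}$. By (\ref{mom}) and Fatou's lemma, $\rho(v/\rho)^{-\varepsilon}$ is integrable on this set. Hence $v>0$ a.e. there.
\end{proof}

\begin{theorem}\label{main}
Assume that the resolvent has the compactness property and that {\rm(H1)--(H4)} are satisfied. Then there exists a calibrated solution for {\rm(\ref{gen})}.
\end{theorem}
\begin{proof}
We work along the subsequence of Proposition \ref{conv}. Put $b^k=\pi^k/v^k$. Put $b=\pi/v$ on $\{\pi>0\}$ and $b=0$ elsewhere, so that $bv=\pi$. It is convenient to extend paths as constants after time $T$, and $b^k,b$ by zero.

Step 1. By (\ref{data1}), $b^k$ is bounded. Given $\omega$, consider the pure jump Markov process with initial law $Z_k^{-1}\rho^k_0\,m$ and generator $a^k_t(\omega)b^k(t,x)A_{n_k}$. Let $P^k$ be the joint law of $\omega$ and this process. The forward equation of a jump process with bounded rates has a unique solution, and (\ref{sys}) reads $\partial_tp^k=A_{n_k}(a^kb^kp^k)$. So under $P^k$ the conditional density of $X_t$ given $\FF'$ is $p^k_t/Z_k$. For $\psi\in D(A)$,
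\begin{equation}\label{mk}
\psi(X_t)-\int_0^ta^k_sb^k(s,X_s)\,K_{n_k}A\psi(X_s)\,ds
\end{equation}
is a $\{\GG_t\}$-martingale under $P^k$. Since $a^k$ is adapted, $P^k$ has property (c).

Let $\eta>0$. Choose a nonnegative $\tilde b\in C_c(Q)$ such that $\int_Q|b-\tilde b|\,v\le\eta$. Then
\[
\Ex^k\int_0^Ta^k_t\,|b^k-\tilde b|(t,X_t)\,dt=Z_k^{-1}\int_Q|\pi^k-\tilde bv^k|\to\int_Q|\pi-\tilde bv|\le\eta .
\]
Here we used the strong convergence of $v^k$ on $\{\pi>0\}$. On $\{\pi=0\}$ the integrand equals $\tilde bv^k$, so weak convergence is enough. By (\ref{ak}),
\begin{equation}\label{appr}
\limsup_{k\to\infty}\Ex^k\int_0^T|a^k_tb^k(t,X_t)-a_t\tilde b(t,X_t)|\,dt\le\eta .
\end{equation}

Step 2. Let $\tau_k$ be bounded stopping times and let $h_k\downarrow0$. The process $a$ is integrable, $\tilde b$ is bounded and $\eta$ is arbitrary. Hence (\ref{appr}) implies that
\[
\Ex^k\int_{\tau_k}^{\tau_k+h_k}a^k_tb^k(t,X_t)\,dt\to0 .
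\]
By (\ref{mk}), for uniformly bounded $\GG_{\tau_k}$-measurable variables $\zeta_k$ we then have
\[
\Ex^k\big[\zeta_k\big(\psi(X_{\tau_k+h_k})-\psi(X_{\tau_k})\big)\big]\to0 .
\]
This holds for $\psi\in D(A)$ and, by density, for $\psi\in C_0(E)$. Apply it to $\psi^2$ with $\zeta_k=1$, and to $\psi$ with $\zeta_k=\psi(X_{\tau_k})$. We get $\Ex^k|\psi(X_{\tau_k+h_k})-\psi(X_{\tau_k})|^2\to0$.

By Aldous's criterion \cite[Theorems 16.10, 16.11]{Ka}, the laws of $X$ under $P^k$ are tight in the Skorokhod space of paths with values in the one-point compactification $\hat E$ of $E$. All the $P^k$ have first marginal $P'$. So a subsequence converges stably to some measure $P$ with first marginal $P'$ (see \cite{JM}). In particular, $\Ex^k\Psi\to\Ex\Psi$ for every measurable $\Psi(\omega,X)$ that is dominated by a $P'$-integrable function and is continuous in $X$ at $P$-a.e. point.

Step 3. We extend functions in $C_0(E)$ by zero to $\hat E$. Let $\mathcal T$ be the set of times at which $X$ is $P$-a.s. continuous. It contains $0$ and has countable complement.

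The law of $X_t$ under $P^k$ converges weakly to $\mu_t$, and $t\mapsto\mu_t$ is weakly continuous by (H1). This gives (a) for $t\in\mathcal T$, and then for all $t$ by right continuity.

Let $\Phi$ be a product of finitely many factors $\psi_i(X_{t_i})$, where $\psi_i\in C(\hat E)$, $t_i\in\mathcal T$ and $t_i\le s$. Let $\zeta$ be bounded and $\FF'$-measurable. The identity $\Ex^k[\zeta\Phi]=\Ex^k[\Ex'(\zeta|\FF'_s)\Phi]$ passes to the limit, and so does the independence of $X_0$ and $\FF'$. Right continuity of $X$ and of $\{\FF'_t\}$ now gives (c).

For $\chi\in C_c(Q)$,
\[
\Ex\int_0^Ta_t\chi(t,X_t)\,dt=\lim_kZ_k^{-1}\int_Qv^k\chi=\int_Qv\chi .
\]
Therefore $v=\rho\beta$ for a Borel function $\beta$ such that $\beta(t,X_t)=\Ex(a_t|X_t)$ for a.e. $t$. In particular, $b=c/\beta$ a.e. on $\{\rho>0\}$, and
\begin{equation}\label{appr2}
\Ex\int_0^Ta_t\,|b-\tilde b|(t,X_t)\,dt=\int_Q|b-\tilde b|\,v\le\eta .
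\end{equation}
Let $\psi\in D(A)$, let $s<t$ belong to $\mathcal T$, and let $\zeta,\Phi$ be as above. Since (\ref{mk}) is a martingale and $K_{n_k}A\psi\to A\psi$ uniformly, (\ref{appr}) and stable convergence yield
\[
\Big|\Ex\Big[\zeta\Phi\Big(\psi(X_t)-\psi(X_s)-\int_s^ta_r\tilde b(r,X_r)A\psi(X_r)\,dr\Big)\Big]\Big|
\le\eta\,\|\zeta\Phi\|_\infty\|A\psi\|_\infty .
\]
By (\ref{appr2}), the same holds with $b$ in place of $\tilde b$ and $2\eta$ in place of $\eta$. Letting $\eta\to0$ and using right continuity, we obtain (b).

It remains to show that $P$ is carried by $\Omega'\times\mathbb D$. Take $h_j\in C_c(E)$ with $0\le h_j\uparrow1$, and put $\psi_j=R_1h_j$. Then $\psi_j\uparrow1$ and $A\psi_j=\psi_j-h_j\to0$ boundedly on $E$. Hence
\[
\Ex\int_0^Ta_tb(t,X_t)|A\psi_j(X_t)|\,dt=\int_Q\pi|A\psi_j|\to0 .
\]
Since $X_T\in E$ a.s., the terminal values of the martingales in (b) with $\psi=\psi_j$ tend to $1$ in $L^1(P)$. By Doob's inequality, $\sup_{t\le T}|\psi_j(X_t)-1|\to0$ in probability. The sets $\{\psi_j\ge1/2\}$ are compact, so almost every path stays in a compact subset of $E$.
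\end{proof}

\section{Applications}\label{s5}

We first return to equation (\ref{lsv}).

\begin{corollary}\label{cor}
Let $\tilde\sigma(t,y)=\sigma(t,e^y)$. Assume that $\inf\tilde\sigma>0$ and that $\tilde\sigma,\partial_y\tilde\sigma,\partial_y^2\tilde\sigma$ are bounded and uniformly H\"older continuous on $[0,T]\times\R$. Let $a$ satisfy {\rm(H4)}. Then on an extension of $\Omega'$ there exist a Brownian motion $W$ independent of $\FF'$ and a strictly positive continuous martingale $S$ such that {\rm(\ref{lsv})} holds. For every $t\in[0,T]$, $S_t$ has the same law as $\bar S_t$. Moreover, every $\{\FF'_t\}$-martingale remains a martingale in the filtration generated by $\{\FF'_t\}$ and $S$.
\end{corollary}
\begin{proof}
Let $E=\R$, let $m$ be Lebesgue measure, and let $A=\frac12\frac{d^2}{dx^2}$. The kernel of $R_1$ is bounded, so Lemma \ref{L} applies and the first condition in (H3)(b) holds. Let $\mu_t$ be the law of $\bar S_t$ and let $c(t,x)=\sigma^2(t,x)x^2\one_{\{x>0\}}$. Then $\int_Q\pi=\Ex\langle\bar S\rangle_T<\infty$, and (H1) follows from It\^o's formula.

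The density $\tilde\rho_t(y)$ of $\log\bar S_t$ is the fundamental solution of
\[
\partial_t\tilde\rho=\tfrac12\partial_y^2(\tilde\sigma^2\tilde\rho)+\tfrac12\partial_y(\tilde\sigma^2\tilde\rho).
\]
The Gaussian estimates of \cite[Section IV.13]{LSU} and \cite{Ar} show that for every $s>0$ there is $\kappa>1$ such that
\[
\tilde\rho_t(y)+|\partial_t\tilde\rho_t(y)|\le\kappa e^{-y^2/\kappa},\qquad
\tilde\rho_t(y)\ge\kappa^{-1}e^{-\kappa y^2},\qquad t\in[s,T].
\]
At $x=e^y$ we have $\rho=e^{-y}\tilde\rho$ and $\pi=\tilde\sigma^2e^y\tilde\rho$. So on $[s,T]$ the logarithms in (H2) and (H3)(b) are $O(1+y^2)$, and both integrals are finite.

Let $S=X$ be given by Theorem \ref{main}. By a cut-off argument, property (b) extends to $\psi\in C_b^2(\R)$. By \cite[Theorem II.2.42]{JS}, $S$ is then a continuous local $\{\GG_t\}$-martingale with
\[
\langle S\rangle_t=\int_0^t\gamma_s\,ds,\qquad\gamma_s=\frac{a_s\,c(s,S_s)}{\beta(s,S_s)} .
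\]
It is a true martingale because $\Ex\langle S\rangle_T=\int_Q\pi<\infty$. By (a), $S$ is nonnegative and $S_T>0$ a.s., so $S$ is strictly positive. Hence $\gamma>0$ a.e. By L\'evy's theorem, $W=\int\gamma^{-1/2}\,dS$ is a $\{\GG_t\}$-Brownian motion, and so it is independent of $\FF'\subset\GG_0$. This gives (\ref{lsv}). The last assertion follows from (c).
\end{proof}

\begin{example}
Hypothesis (H4) holds in each of the following cases.
\begin{enumerate}
\item[(i)] $a$ takes finitely many positive values. No relation between the values is needed.
\item[(ii)] $a$ is the Heston variance, $da_t=\kappa(\theta-a_t)\,dt+\xi\sqrt{a_t}\,dB_t$, with $a_0,\kappa,\theta,\xi>0$. The law of $a_t$ is a scaled noncentral chi-square law, and $\Ex'a_t^{-\varepsilon}\le Ct^{-\varepsilon}$ for $\varepsilon<1\wedge(2\kappa\theta/\xi^2)$. The Feller condition is not required.
\item[(iii)] $a=e^Y$, where $Y$ is a continuous adapted Gaussian process. This covers lognormal factors, including the non-Markovian ones of rough volatility models.
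\end{enumerate}
By the last assertion of Corollary \ref{cor}, in case (ii) the pair $(W,B)$ is a planar Brownian motion in the filtration generated by $\{\FF'_t\}$ and $S$. Thus $(S,a)$ is a weak solution of the two-dimensional McKean--Vlasov system.
\end{example}

\begin{example}
Let $A=\frac12\frac{d^2}{dx^2}$, $c=1$ and $\mu_t=\mathcal N(0,t)$. Then (H1), (H2) and (H3)(b) hold. For every $a$ satisfying (H4) we obtain, as in Corollary \ref{cor}, a martingale
\[
X_t=\int_0^t\sqrt{a_s/\Ex(a_s|X_s)}\;dW_s
\]
with the marginals of Brownian motion. If $X$ is itself a Brownian motion, then $a_t=\Ex(a_t|X_t)$ for a.e. $t$ and $X=W$. Since $W$ is independent of $a$, this forces $a_t$ to be deterministic for a.e. $t$. So every other factor produces a fake Brownian motion. For factors with finitely many values subject to the algebraic condition mentioned in the introduction, this construction is due to \cite{JZ}.
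\end{example}

We end with an example in which the general form of the compactness property is needed.

\begin{example}
Suppose that the process generated by $A$ satisfies the assumption of Lemma \ref{L}, and let $\{T_t\}$ be its semigroup. Let $\rho_0$ be a probability density in the domain of the $L^1$-generator such that $|A\rho_0|\le M\rho_0$ for some constant $M$. Put $c=1$ and $\rho_t=T_t\rho_0$. Then $|\dot\rho_t|=|T_tA\rho_0|\le M\rho_t$, so (H1), (H2) and (H3)(a) hold. By Theorem \ref{main}, every factor satisfying (H4) can be used as a random activity rate of the process, normalized as in (\ref{gen}), without changing the one-dimensional distributions.

For instance, let $A$ generate the symmetric variance gamma process on $\R$, with L\'evy measure $|y|^{-1}e^{-|y|}\,dy$. Its transition probabilities are absolutely continuous. If $\rho_0$ is proportional to $(1+x^2)^{-1}$, then
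\[
|\rho_0(x+y)-\rho_0(x)|\le C|y|(1+y^2)\rho_0(x),
\]
and hence $|A\rho_0|\le M\rho_0$. The symbol of $-A$ is $\log(1+\xi^2)$, so the energy space is not embedded in any Sobolev space of positive order.
\end{example}

\end{document}
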